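\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm0}{Theorem}[section]
\newtheorem{cor0}[thm0]{Corollary}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Ord}{Ord}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Qp}{{\mathbb Q}_p}
\newcommand{\oE}{{\mathcal O}_E}
\newcommand{\oF}{{\mathcal O}_F}
\newcommand{\PP}{{\mathbb P}^1(F)}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\wV}{\widehat V}

\title[Universal unitary completions for $\GL_2(F)$]{On the non-admissibility of universal unitary completions for $\GL_2(F)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
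Let $F$ be a finite extension of $\Qp$ and $V$ a locally analytic representation of $\GL_2(F)$ built from finitely many principal series and locally algebraic representations. We show that the universal unitary completion of $V$ is finitely presented modulo $p$. When $F\ne\Qp$ we deduce that all its admissible subrepresentations are ordinary. Thus, as was expected, it is never admissible unless it is zero or ordinary.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The first non-ordinary Banach spaces of the $p$-adic Langlands correspondence for $\GL_2(\Qp)$ were obtained by completion. One starts from a locally algebraic representation or a locally analytic principal series, and completes it with respect to the finest continuous invariant seminorm. Breuil (\cite{Br1}), Berger--Breuil (\cite{BB}) and Colmez (\cite{Col}) showed that this yields the admissible irreducible representations attached to crystabelline, and more generally trianguline, Galois representations.

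The construction makes sense for $G=\GL_2(F)$ with $F$ any finite extension of $\Qp$. Its result, the universal unitary completion $\wV$ of a representation $V$ (\cite{Em1}), was described explicitly for principal series by De Ieso (\cite{DI2}). It is known to be nonzero in many cases (\cite{Vi}, \cite{KdS}, \cite{DI1}, \cite{CEGGPS}). For $F\ne\Qp$, however, a single $V$ should correspond to a whole family of Galois representations. One therefore expects $\wV$ to be too big to be admissible (see \cite{Br2} for a discussion of the passage from $\Qp$ to $F$). The aim of this article is to prove this, for all $F\ne \Qp$, all $p$, and all weights and slopes.

Fix a finite extension $E$ of $\Qp$ and a unitary central character $\zeta$. Say that a closed subrepresentation of a locally $\Qp$-analytic principal series of $G$ is \emph{local} if it is stable under multiplication by the characteristic functions of compact open subsets of $\PP$. Examples are the principal series themselves, and their subspaces of functions that are locally polynomial of bounded degree with respect to some of the embeddings $F\hookrightarrow E$. Let $\cC$ be the class of locally analytic representations of $G$ on spaces of compact type, with central character $\zeta$, that have a finite filtration by closed subrepresentations in which each graded piece is either irreducible locally algebraic or a local subrepresentation of a principal series. The extensions between the pieces are arbitrary.

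Call a unitary Banach representation of $G$ \emph{ordinary} if, after a finite extension of scalars, it has a finite filtration by closed subrepresentations with graded pieces among
\begin{equation}\label{list}
\eta\circ\det,\qquad \widehat{\St}\otimes(\eta\circ\det),\qquad \big(\Ind_{B^-}^G\delta\big)^{C^0}.
\end{equation}
Here $\eta$ and $\delta$ are unitary characters and $\widehat\St=C^0(\PP,E)/E$.

\begin{thm0}[Theorem \ref{main}]\label{mainintro}
Assume $F\ne\Qp$ and let $V\in\cC$. Every admissible closed subrepresentation of $\wV$ is ordinary. In particular, no admissible non-ordinary Banach representation of $G$ is the universal unitary completion of an object of $\cC$.
\end{thm0}

For locally algebraic representations this takes the following form. We write $V_N$ for the coinvariants under the upper unipotent subgroup, a finite dimensional representation of the diagonal torus $T$.

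\begin{cor0}[Corollary \ref{localg}]\label{localgintro}
Assume $F\ne \Qp$. Let $V$ be an absolutely irreducible locally algebraic representation of $G$ with unitary central character. Suppose that $V$ is not a twist of the smooth Steinberg representation and that no character of $T$ occurring in $V_N\otimes_E\overline E$ is unitary.\\
(i) If $V$ has an invariant norm, then $\wV$ is not admissible.\\
(ii) If $V$ is contained in an admissible unitary Banach representation with invariant unit ball $\Theta$, then the $\oE[G]$-module $V\cap\Theta$ is not finitely generated.
\end{cor0}

Part (ii) applies to the lattices induced by completed cohomology. Theorem \ref{mainintro} is deduced from the following finiteness statement, in which $F=\Qp$ is allowed.

\begin{thm0}[Theorem \ref{coherent} \& Proposition \ref{lattice}]\label{fpintro}
For $V\in \cC$ the completion $\wV$ exists. It has a $G$-stable open bounded lattice whose reduction modulo a uniformizer of $E$ is a finitely presented smooth representation of $G$.
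\end{thm0}

The link between the two theorems is the result of Schraen (\cite{Sc}, for $[F:\Qp]=2$) and Wu (\cite{Wu}) that supersingular representations are not finitely presented when $F\ne\Qp$. We combine it with Emerton's derived ordinary parts (\cite{Em2}, \cite{Em3}, \cite{Ha}). When $V$ is locally algebraic and has an invariant norm, a finitely presented lattice is also provided by Vign\'eras' description of integral structures through coefficient systems on the tree (\cite{Vi}). That description, the closest earlier result to Theorem \ref{fpintro}, concerns coefficient systems of finite rank and does not cover the locally analytic case.

The difficulty in Theorem \ref{fpintro} is that $\wV$ is the quotient of a completed compact induction by the \emph{closure} of a space of relations. Taking the closure could add infinitely many relations modulo $p$. We show that it adds none by restricting to a free cocompact lattice $\Gamma\subset\SL_2(F)$. This does not change the completion (Lemma \ref{restrict}). Over $\Gamma$, the presentation of principal series by a compact operator, due to Kohlhaase and Schraen (\cite{KS}), reduces to a finite matrix over the Banach algebra $c_0(\Gamma,E)$. One then applies the last result of this introduction.

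\begin{thm0}[Theorem \ref{closed}]\label{closedintro}
Let $\Gamma$ be a free group. Every finitely generated submodule of $c_0(\Gamma,E)^n$ is closed and free.
\end{thm0}

The proof rests on the ascending chain condition for submodules with boundedly many generators over a free ideal ring. It is modelled on Cohn's inertia theorems for power series rings (\cite[Ch.~2]{Coh}). The same chain condition is used again in \S~\ref{modp} to bound lengths.

We prove nothing new about the non-vanishing of $\wV$. The method also relies on the freeness of $\Gamma$, and we have no analogue of Theorem \ref{mainintro} for $\GL_n(F)$ with $n\geq 3$.

We end with some notation. We put $d=[F:\Qp]$ and let $\varpi_F$ be a uniformizer of $\oF$. The field $E$ contains the images of all embeddings of $F$ into $\overline E$; its uniformizer is $\varpi$ and its residue field is $k$. We write $Z$ for the centre of $G$, $K=\GL_2(\oF)$, and $B=TN$, $B^-$ for the upper and lower triangular Borel subgroups. All representations of $G$ have central character $\zeta$ or a reduction of $\zeta$. Modules are left modules. A smooth representation over a field is \emph{finitely presented} if it is the quotient of some $\cInd_{KZ}^G\sigma$, with $\sigma$ finite dimensional, by a finitely generated subrepresentation.

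\section{Banach modules over a free group}

We prove Theorem \ref{closedintro} and introduce the class of Banach representations to which the completions will belong.

\subsection{Preliminaries}\label{prel}

We collect what we need about the group algebra of a free group.

Fix a discrete, torsion-free, cocompact subgroup $\Gamma$ of $\SL_2(F)$. Such subgroups exist and are free of finite rank (\cite[\S~II.1.5]{Se}); let $r$ be the rank. Since $Z\SL_2(F)$ has finite index in $G$, we have $G=\Gamma ZC$ for a compact set $C$. The group $\Gamma$ acts freely, with finitely many orbits, on the vertices and on the oriented edges of the tree of $G$. For a smooth vector $v$ the set $Cv$ is finite. Hence a smooth representation of $G$ is finitely generated if and only if it is finitely generated over $\Gamma$. It follows that a smooth representation over a field which is finitely presented over $\Gamma$ is finitely presented over $G$.

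We use the theorem of Cohn and Lewin that \emph{every submodule of a free $k[\Gamma]$-module is free} (\cite{Coh}, \cite{Le}). Ranks are well defined thanks to the augmentation. So $k[\Gamma]$ is coherent, and a finitely presented module $M$ has a resolution
$$0\longrightarrow k[\Gamma]^m\longrightarrow k[\Gamma]^n\longrightarrow M\longrightarrow 0 .$$
The integer $\chi(M)=n-m$ equals $\dim H_0(\Gamma,M)-\dim H_1(\Gamma,M)$, so it is additive in exact sequences. If $M$ is finite dimensional, then $\chi(M)=(1-r)\dim M$. Part (i) of the next lemma is due to Cohn; we recall its proof.

\begin{lem}\label{acc}
(i) In $k[\Gamma]^n$, an increasing sequence of submodules each generated by $m$ elements is stationary.\\
(ii) In a finitely presented $k[\Gamma]$-module $M$, an increasing sequence of finitely generated submodules $M_j$ with $\chi(M_j)$ bounded above is stationary.
\end{lem}
\begin{proof}
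(i) The union is free. If its rank exceeded $m$, it would have a free direct summand of rank $m+1$. This summand would lie in one term of the sequence, and would be a quotient of that term, which is impossible. So the union is finitely generated.

(ii) With a resolution of $M$ as above, the inverse image of $M_j$ in $k[\Gamma]^n$ is free of rank $m+\chi(M_j)$. Apply (i).
\end{proof}

\subsection{Finitely generated submodules are closed}

We prove Theorem \ref{closedintro} in an integral form. Only the freeness of $\Gamma$ is used.

Put $R=\varprojlim_n(\oE/\varpi^n)[\Gamma]$ and $R_E=R[1/p]=c_0(\Gamma,E)$. For a submodule $X\subseteq R^n$, let $\overline X$ be its image in $k[\Gamma]^n$.

\begin{thm}\label{closed}
Let $X\subseteq R^n$ be a finitely generated submodule. There are $c\geq0$ and a free submodule $X'\subseteq R^n$ of finite rank such that $\varpi^cX'\subseteq X\subseteq X'$ and $X'/\varpi X'\rightarrow k[\Gamma]^n$ is injective. In particular $X[1/p]$ is free over $R_E$ and closed in $R_E^n$.
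\end{thm}
\begin{proof}
Suppose that $X$ has $m$ generators. We construct submodules $X=X_0\subseteq X_1\subseteq\cdots$ of $R^n$, each with $m$ generators, such that
\begin{equation}\label{step}
\varpi X_{j+1}=X_j\cap \varpi R^n .
\end{equation}
Let $x_1,\dots,x_m$ generate $X_j$. The induced surjection $k[\Gamma]^m\rightarrow\overline{X_j}$ has free image, so it splits, and its kernel is free. Every element of $\GL_m(k[\Gamma])$ lifts to $\GL_m(R)$, because $R$ is $\varpi$-adically complete. We may therefore change the generators so that the reductions of $x_1,\dots,x_s$ form a basis of $\overline{X_j}$, while $x_{s+1},\dots,x_m$ lie in $\varpi R^n$. Let $X_{j+1}$ be generated by
$$x_1,\dots,x_s,\ \varpi^{-1}x_{s+1},\dots,\varpi^{-1}x_m .$$
An element $\sum a_ix_i$ lies in $\varpi R^n$ if and only if $a_1,\dots,a_s\in\varpi R$. This gives (\ref{step}).

By (i) of Lemma \ref{acc} there is $c$ with $\overline{X_j}=\overline{X_c}$ for all $j\geq c$. Let $X'\subseteq X_c$ be generated by lifts of a basis of $\overline{X_c}$. The corresponding map from a free module to $R^n$ is injective modulo $\varpi$, hence an isometry. Thus $X'$ is free and closed, and $X'/\varpi X'$ injects into $k[\Gamma]^n$. By (\ref{step}) we have $\varpi^cX'\subseteq X$. For $j\geq c$ the equality $\overline{X_j}=\overline{X'}$ gives
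$$X_j=X'+(X_j\cap\varpi R^n)=X'+\varpi X_{j+1}.$$
Hence $X\subseteq X'+\varpi^iR^n$ for all $i$, and $X\subseteq X'$.
\end{proof}

\subsection{Coherent representations}

We pass from finite presentation over $R_E$ to finite presentation modulo $\varpi$.

A unitary Banach representation of $\Gamma$ or of $G$ is an $R_E$-module. We call it \emph{coherent} if this module is finitely presented. By the open mapping theorem, its topology is then the quotient topology of any presentation. By Theorem \ref{closed}, a finitely generated submodule of a coherent representation is closed, and the quotient is coherent.

\begin{prop}\label{lattice}
A coherent unitary Banach representation $\Pi$ of $G$ has a $G$-stable open bounded lattice $\Theta$ such that $\Theta/\varpi\Theta$ is finitely presented over $k[\Gamma]$.
\end{prop}
\begin{proof}
By Theorem \ref{closed}, $\Pi$ has a $\Gamma$-stable open bounded lattice $L=R^n/X'$ with $X'$ finitely generated. Choose a $G$-stable open bounded lattice $\Theta_0$ and $c\geq 0$ with $\varpi^c\Theta_0\subseteq L\subseteq\Theta_0$. Let $\Theta\subseteq \Theta_0$ be the inverse image of the $G$-subrepresentation of $\Theta_0/\varpi^c\Theta_0$ generated by the $n$ generators of $L$. Then $L\subseteq\Theta\subseteq\varpi^{-c}L$. By \S~\ref{prel}, the module $\Theta/\varpi^c\Theta_0$ is finitely generated over $\oE[\Gamma]$. So are its quotient $\Theta/L$ and the module $L/\varpi L$, and hence so is $\Theta/\varpi L$.

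The ring $(\oE/\varpi^{c+1})[\Gamma]$ is coherent, as it has a finite filtration whose graded pieces are the coherent module $k[\Gamma]$. Over this ring $\varpi^{-c}L/\varpi L$ is finitely presented. Therefore its finitely generated submodule $\Theta/\varpi L$ is finitely presented. Reducing modulo $\varpi$ gives the result.
\end{proof}

\section{Universal unitary completions}

We show that $\wV$ is coherent for all $V\in\cC$. In this section $F$ is arbitrary.

\subsection{Restriction to $\Gamma$}

We check that the completion can be computed over $\Gamma$.

Let $V$ be a locally analytic representation of $G$ on a space of compact type. By definition $\wV$, if it exists, is the unitary Banach representation of $G$ representing the functor of continuous equivariant maps from $V$ to unitary Banach representations. Equivalently, it is the Hausdorff completion of $V$ for a continuous invariant seminorm that dominates every other one up to a constant. Define $\wV_\Gamma$ in the same way, with $\Gamma$ in place of $G$.

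\begin{lem}\label{restrict}
If $\wV_\Gamma$ exists, then $\wV$ exists and $\wV=\wV_\Gamma$.
\end{lem}
\begin{proof}
Let $q$ be a seminorm defining $\wV_\Gamma$. Since $\zeta$ is unitary,
$$q'(v)=\sup_{g\in G}q(gv)=\sup_{g\in C}q(gv).$$
This seminorm is $G$-invariant. It is continuous by the Banach--Steinhaus theorem, since $V$ is barrelled and $C$ is compact. So $q'$ is dominated by $q$, and $q\leq q'$. Every continuous $G$-invariant seminorm is dominated by $q$, hence by $q'$.
\end{proof}

\subsection{Presentations of principal series}

We recall the presentation of \cite{KS} in the form that we need, including local subrepresentations and coefficients in $k$.

Let $V$ be either a local subrepresentation of a locally analytic principal series, or the smooth induction $\Ind_{B^-}^G\sigma$ of a finite dimensional smooth representation $\sigma$ of $T$ over $k$. We view its elements as sections of an equivariant bundle on $\PP$.

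For an oriented edge $e$ of the tree, let $D_e\subset\PP$ be the set of ends reached through $e$. The \emph{children} of $e$ are the edges that start at the endpoint of $e$, other than the opposite edge $\bar e$. Then $D_e$ is the disjoint union of the $D_{e'}$ over the children $e'$ of $e$. The group $G$ is transitive on oriented edges.

Let $e_0$ be the edge with $D_{e_0}=\oF$. Its stabilizer is $IZ$, with $I$ an Iwahori subgroup. Sections supported in $D_{e_0}$ are functions of $z\in\oF$. The group $I$ acts on them by the substitutions $z\mapsto(az+b)/(cz+d')$ with $c\in\varpi_F\oF$, followed by the action of the inducing representation evaluated on $cz+d'$ and on the determinant.

In the analytic case, let $A_n$ be the Banach space of functions on $\oF$ that are given on each coset $a+\varpi_F^n\oF$ by an element of the Tate algebra in the variables $\tau((z-a)/\varpi_F^n)$, for $\tau:F\hookrightarrow E$. The union of the $A_n$ is the space of locally $\Qp$-analytic functions, and the inclusions $A_{n-1}\rightarrow A_n$ are compact. In the smooth case, let $A_n$ be the finite dimensional space of $\sigma$-valued functions on $\oF/\varpi_F^n$. In both cases fix $n\geq1$ so large that $A_n$ is stable under $I$. Put
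$$A(e_0)=V\cap A_n,\qquad A(ge_0)=gA(e_0)\quad(g\in G).$$
In the analytic case $A(e_0)$ is closed in $A_n$, so each $A(e)$ is a Banach space.

Identify a child $e'$ of $e_0$ with $e_0$ by $z\mapsto a+\varpi_Fz$. Up to an invertible constant, restriction to $D_{e'}$ becomes $f(z)\mapsto f(a+\varpi_Fz)$, which sends $A_{j}$ to $A_{j-1}$. Since $V$ is local, for every edge $e$ and child $e'$ we obtain a map $A(e)\rightarrow A(e')$, $f\mapsto f1_{D_{e'}}$. It is compact in the analytic case. Let $U$ be the endomorphism of $\bigoplus_eA(e)$ given by the sum of these maps.

\begin{lem}\label{pres}
The sum of sections gives a $G$-equivariant exact sequence
$$0\longrightarrow\bigoplus_eA(e)\xrightarrow{\ 1-U\ }\bigoplus_eA(e)\longrightarrow V\longrightarrow0 .$$
\end{lem}
\begin{proof}
It is a complex. Fix a vertex $v_0$. Let $P_m$ be the set of edges pointing away from $v_0$ and ending at distance $m$ from it. The $D_e$ for $e\in P_m$ partition $\PP$. For $f\in V$ and $m$ large we have $f1_{D_e}\in A(e)$ for all $e\in P_m$, since each subdivision sends $A_j$ to $A_{j-1}$. This proves surjectivity.

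At most one child of an edge points towards $v_0$, and that child is closer to $v_0$. So, modulo the image of $1-U$, every element is supported on $P_m$ for some $m$. The sum map is injective on such elements. This proves exactness in the middle.

Finally, suppose that $(f_e)\ne0$ is fixed by $U$. Let $Y$ be the smallest subtree containing the edges of its support. Let $v$ be a leaf of $Y$ and $e$ the edge of $Y$ ending at $v$. The edges having $\bar e$ as a child are outside $Y$, so $f_{\bar e}=0$. Each child $e'$ of $e$ is outside $Y$, and $e$ is the only edge of $Y$ having $e'$ as a child. So $f_e1_{D_{e'}}=f_{e'}=0$ for all $e'$, and $f_e=0$. This contradicts the minimality of $Y$.
\end{proof}

Let $A$ be the sum of the $A(e)$ over representatives of the finitely many $\Gamma$-orbits of oriented edges. In the analytic case, Lemma \ref{pres} becomes a presentation
\begin{equation}\label{gammapres}
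E[\Gamma]\otimes A\xrightarrow{\ 1-U\ }E[\Gamma]\otimes A\longrightarrow V\longrightarrow0,\qquad U(1\otimes a)=\sum_\gamma\gamma\otimes u_\gamma(a).
\end{equation}
The sum is finite, the $u_\gamma$ are compact operators on the Banach space $A$, and $A\rightarrow V$ is continuous. In the smooth case, the first two terms of the sequence are free $k[\Gamma]$-modules of the same finite rank. Therefore
\begin{equation}\label{chizero}
\chi\big(\Ind_{B^-}^G\sigma\big)=0 .
\end{equation}

\subsection{Coherence of the completion}

We prove Theorem \ref{fpintro}. In view of Proposition \ref{lattice} and \S~\ref{prel}, it follows from the next statement.

\begin{thm}\label{coherent}
For $V\in\cC$, the completion $\wV$ exists and is coherent.
\end{thm}
\begin{proof}
By Lemma \ref{restrict} it suffices to treat $\wV_\Gamma$. We use induction on the length of the filtration. Thus we have an exact sequence $0\rightarrow V'\rightarrow V\rightarrow V''\rightarrow0$ in which $\widehat{V'}_\Gamma$ exists and is coherent, and $V''$ is a single graded piece.

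\noindent{\bf Step 1}\\
There is a presentation
$$E[\Gamma]\otimes A'\xrightarrow{\ \partial\ }E[\Gamma]\otimes A\longrightarrow V''\longrightarrow0$$
in which either $A$ and $A'$ are finite dimensional, or $A'=A$ and $\partial=1-U$ is as in (\ref{gammapres}). We only have to consider $V''=\pi\otimes W$, with $\pi$ smooth irreducible and $W$ algebraic. In characteristic $0$, finitely generated smooth representations are noetherian (\cite{Be}). So $\pi$ is the cokernel of a map $\cInd_{KZ}^G\sigma_1\rightarrow\cInd_{KZ}^G\sigma_0$ with $\sigma_0,\sigma_1$ finite dimensional. After tensoring with $W$, both terms are free $E[\Gamma]$-modules of finite rank.

\noindent{\bf Step 2}\\
We lift $A\rightarrow V''$ to a continuous map $A\rightarrow V$. Write $V$ as a countable increasing union of Banach spaces $V_j$. Then $V''$ is the union of the Banach spaces $V_j/(V_j\cap V')$. The map $A\rightarrow V''$ factors continuously through one of them (\cite[Cor.~8.9]{Sch}). It lifts to $V_j$ because $A$ has an orthonormal basis for some equivalent norm.

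Let $s:E[\Gamma]\otimes A\rightarrow V$ be the equivariant extension of the lift. The map $\epsilon=s\circ\partial$ takes values in $V'$, and
$$E[\Gamma]\otimes A'\xrightarrow{\ (-\epsilon,\partial)\ }V'\oplus(E[\Gamma]\otimes A)\longrightarrow V\longrightarrow0$$
is exact. Give $E[\Gamma]\otimes A$ the direct sum topology. By the open mapping theorem (\cite[Prop.~8.8]{Sch}), $V$ has the quotient topology. It follows from the universal property that $\wV_\Gamma$ exists, and that it is the quotient of the target of
$$\Phi=(-\widehat\epsilon,\widehat\partial):c_0(\Gamma,A')\longrightarrow\widehat{V'}_\Gamma\oplus c_0(\Gamma,A)$$
by the closure of the image of $\Phi$.

\noindent{\bf Step 3}\\
If $A$ and $A'$ are finite dimensional, the target of $\Phi$ is coherent and the image is finitely generated. So the image is closed, and $\wV_\Gamma$ is coherent.

In the other case choose an orthonormal basis of $A$. As the finitely many $u_\gamma$ are compact, we can split the basis to get $A=A_f\oplus A_\infty$ with the following properties: $A_f$ is finite dimensional, and the composite of each $u_\gamma$ with the projection to $A_\infty$ has norm $<1$. The component
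$$c_0(\Gamma,A_\infty)\longrightarrow c_0(\Gamma,A_\infty)$$
of $\Phi$ then differs from the identity by an operator of norm $<1$, so it is invertible. Hence $\Phi(c_0(\Gamma,A_\infty))$ is a $\Gamma$-stable topological complement of
$$M=\widehat{V'}_\Gamma\oplus c_0(\Gamma,A_f)$$
in the target of $\Phi$. The cokernel of $\Phi$ is therefore the quotient of $M$ by the image of an $R_E$-linear map from $c_0(\Gamma,A_f)$. Now $M$ is coherent and this image is finitely generated, so we conclude as before.
\end{proof}

\section{Admissible subrepresentations}

We prove Theorem \ref{mainintro} and Corollary \ref{localgintro}. From now on $d\geq2$.

\subsection{Reminders in characteristic $p$}\label{remind}

We state the results on smooth representations that we use.

By \cite{BL}, an irreducible smooth representation of $G$ over $\overline k$ with a central character is a character, a twist of the Steinberg representation, an irreducible principal series, or supersingular.

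\begin{thm}[\cite{Sc}, \cite{Wu}]\label{wu}
If $F\neq\Qp$, an irreducible supersingular representation of $G$ over $\overline k$ is not finitely presented.
\end{thm}

Let $\cN$ be the category of admissible smooth representations of $G$ of finite length on torsion $\oE$-modules that have no supersingular constituent over $\overline k$. It is stable under subquotients and extensions. Recall that quotients of admissible representations are admissible, and that a nonzero admissible representation has an irreducible subrepresentation. Recall also that $\SL_2(F)$ acts trivially on a smooth representation of finite cardinality, since the kernel of the action is an open normal subgroup.

Emerton (\cite{Em2}, \cite{Em3}) defines a cohomological $\delta$-functor $H^i\Ord$ from admissible smooth representations of $G$ over $\oE/\varpi^n$ to admissible smooth representations of $T$. It is built from the Hecke action on $H^i(N(\oF),-)$, and it commutes with finite extensions of $k$. We use the following facts.
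\begin{itemize}
\item[(a)] The functor $\Ord=H^0\Ord$ is right adjoint to $\Ind_{B^-}^G$, and the unit $\sigma\rightarrow\Ord(\Ind_{B^-}^G\sigma)$ is an isomorphism (\cite[\S\S~4.3, 4.4]{Em2}).
\item[(b)] The functor $H^d\Ord$ is a twist of $\pi\mapsto\pi_N$ (\cite[\S~3.6]{Em3}).
\item[(c)] For $d\geq2$, the functor $H^1\Ord$ vanishes on principal series (\cite[\S~4.2]{Ha}).
\end{itemize}

\begin{lem}\label{ord}
The functor $H^1\Ord$ vanishes on $\cN$, so $\Ord$ is exact on $\cN$. For $\tau$ irreducible in $\cN$, the space $\Ord\tau$ is finite dimensional, and it is zero if and only if $\tau$ is finite dimensional.
\end{lem}
\begin{proof}
By d\'evissage, extension of $k$ and twisting, it is enough to consider principal series, the trivial representation and the Steinberg representation $\St$. The first case follows from (a) and (c).

The Hecke action of $\mathrm{diag}(p,1)$ on $H^i(\oF,k)$ factors through corestriction from $p\oF$ to $\oF$. This is dual to restriction in degree $d-i$, which vanishes for $i<d$. So $H^i\Ord(1)=0$ for $i<d$.

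The sequence $0\rightarrow1\rightarrow\Ind_{B^-}^G1\rightarrow\St\rightarrow0$ now shows that $\Ord\St$ has dimension $1$. It also identifies $H^1\Ord\St$ with the kernel of $H^2\Ord(1)\rightarrow H^2\Ord(\Ind_{B^-}^G1)$. For $d>2$ the source is zero. For $d=2$ the map is injective by (b), because evaluation at the fixed point of $N$ in $\PP$ is $N$-invariant and nonzero on constants.
\end{proof}

\subsection{A finite length result}\label{modp}

We describe the admissible subrepresentations of a finitely presented representation.

\begin{prop}\label{finitelength}
Let $\pi$ be a smooth representation of $G$ over $k$ that is finitely presented over $k[\Gamma]$. Then every admissible subrepresentation $\pi'\subseteq\pi$ lies in $\cN$.
\end{prop}
\begin{proof}
{\bf Step 1}\\
We show that every subrepresentation of $\pi'$ of finite length lies in $\cN$. Each term of a composition series is finitely generated over $k[\Gamma]$, hence finitely presented by coherence. So each constituent $\tau$ is finitely presented over $k[\Gamma]$. The representation $\tau\otimes_k\overline k$ is a finite direct sum of irreducible ones. They are finitely presented over $\Gamma$, and thus over $G$. By Theorem \ref{wu} none is supersingular.

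\noindent{\bf Step 2}\\
We show that $\Ord\pi'$ is finite dimensional. It is an admissible representation of the abelian group $T$, so it is the union of an increasing sequence of finite dimensional subrepresentations $\sigma_j$. By (a) we get maps $\Ind_{B^-}^G\sigma_j\rightarrow\pi'$. Let $\kappa_j$ be their kernels and $\pi_j$ their images. The $\pi_j$ increase, $\sigma_j\subseteq\Ord\pi_j$, and $\Ord\kappa_j=0$.

Since $\kappa_j\in\cN$, Lemma \ref{ord} shows that $\kappa_j$ is finite dimensional. So $\SL_2(F)$ acts trivially on it. As $G=B^-\SL_2(F)$, evaluation at $1$ embeds $\kappa_j$ in
$$(\Ord\pi')^{T\cap\SL_2(F)} .$$
This space is finite dimensional, because $Z(T\cap\SL_2(F))$ is open in $T$ and $Z$ acts by a smooth character. By (\ref{chizero}), the integers
$$\chi(\pi_j)=-\chi(\kappa_j)=(r-1)\dim\kappa_j$$
are therefore bounded. By (ii) of Lemma \ref{acc}, the sequence $\pi_j$ is stationary. Hence $\Ord\pi'=\Ord\pi_j$ for $j$ large, and this is finite dimensional.

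\noindent{\bf Step 3}\\
By Step 1 and Lemma \ref{ord}, a subrepresentation of $\pi'$ of finite length has at most $\dim\Ord\pi'$ infinite dimensional constituents. Choose one, $\pi''$, for which their number is maximal. Every subrepresentation of finite length of $\pi'/\pi''$ is then finite dimensional. So it lies in $(\pi'/\pi'')^{\SL_2(F)}$, which is finite dimensional by admissibility. Thus $\pi'$ has a largest subrepresentation of finite length. The quotient is admissible and has no irreducible subrepresentation, so it is zero.
\end{proof}

\subsection{Proof of the main theorem}

We return to characteristic $0$.

\begin{prop}\label{ordinary}
Let $\Pi$ be a unitary Banach representation of $G$ with a stable open bounded lattice $\Theta$ such that $\Theta/\varpi\Theta\in\cN$. Then $\Pi$ is ordinary.
\end{prop}
\begin{proof}
The hypothesis passes to finite extensions of scalars, and to subquotients with their induced lattices. It implies that $\Pi$ is admissible, of length bounded independently of the extension of scalars. So we may assume that $\Pi$ is absolutely irreducible.

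Suppose that $\Pi$ is finite dimensional. Then $\SL_2(F)$ acts trivially on each $\Theta/\varpi^n\Theta$, hence on $\Pi$. So $\Pi$ is a character.

Otherwise $\Ord(\Theta/\varpi\Theta)\ne0$ by Lemma \ref{ord}. As $\Ord$ is exact on $\cN$, the module
$$\sigma^0=\varprojlim_n\Ord(\Theta/\varpi^n\Theta)$$
is free of finite nonzero rank over $\oE$, with $\sigma^0/\varpi^n\sigma^0=\Ord(\Theta/\varpi^n\Theta)$. After enlarging $E$, it contains a saturated $T$-stable submodule of rank one, on which $T$ acts by a unitary character $\delta$. Applying (a) for all $n$ and passing to the limit gives a nonzero continuous map
$$\big(\Ind_{B^-}^G\delta\big)^{C^0}\longrightarrow\Pi .$$
Its image is closed because both sides are admissible (\cite{ST}), so it is surjective.

The reduction of the source has exactly one infinite dimensional constituent, and $\Pi$ is infinite dimensional. So the kernel is finite dimensional, and $\SL_2(F)$ acts trivially on it. Either the kernel is zero, or $\delta=\eta\circ\det$ and the kernel is the line spanned by $\eta\circ\det$. In both cases $\Pi$ is in the list (\ref{list}).
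\end{proof}

\begin{thm}\label{main}
Every admissible closed subrepresentation of a coherent unitary Banach representation of $G$ is ordinary. This applies in particular to $\wV$ for $V\in\cC$.
\end{thm}
\begin{proof}
Let $\Pi$ be coherent and $\Pi'\subseteq\Pi$ closed and admissible. Take $\Theta$ as in Proposition \ref{lattice} and put $\Theta'=\Theta\cap\Pi'$. Then $\Theta'/\varpi\Theta'$ is an admissible subrepresentation of $\Theta/\varpi\Theta$. It lies in $\cN$ by Proposition \ref{finitelength}, so $\Pi'$ is ordinary by Proposition \ref{ordinary}. The last assertion follows from Theorem \ref{coherent}.
\end{proof}

\subsection{The locally algebraic case}

We make Theorem \ref{main} explicit for locally algebraic representations.

\begin{cor}\label{localg}
Let $V$ be as in Corollary \ref{localgintro}. Then $\wV$ is zero or not admissible, and assertions (i) and (ii) of that corollary hold.
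\end{cor}
\begin{proof}
Suppose that $\wV$ is nonzero and admissible. By Theorem \ref{main}, after enlarging $E$, it has a quotient $\Pi$ in the list (\ref{list}). The map $V\rightarrow\Pi$ has dense image, so it is nonzero, and hence injective.

Suppose first that $\Pi$ is a character or a principal series. Then $V$ embeds in $(\Ind_B^G\delta')^{C^0}$ for a unitary character $\delta'$. Evaluation at $1$ gives a nonzero $T$-equivariant map $V_N\rightarrow\delta'$, contrary to the hypothesis.

Suppose now that $\Pi=\widehat\St\otimes(\eta\circ\det)$. Let $f\in C^0(\PP,E)$ have image in $V$. Then $f$ spans a finite dimensional representation of a compact open subgroup of $\SL_2(F)$. So $f$ is locally analytic, and it is killed by a power of each root vector of the Lie algebra. In a local coordinate $z$, put $z_\tau=\tau(z)$ for $\tau:F\hookrightarrow E$. Up to sign, the root vectors act by $\partial/\partial z_\tau$ and $z_\tau^2\,\partial/\partial z_\tau$. The first ones show that $f$ is locally polynomial in the $z_\tau$. The second ones then show that $f$ is locally constant. Hence $V$ is a twist of the smooth Steinberg representation, which is also excluded.

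This proves the first assertion. If $V$ has an invariant norm, then $\wV\ne0$, whence (i). In the situation of (ii), suppose that $V\cap\Theta$ is finitely generated over $\oE[G]$. Every invariant seminorm on $V$ is then bounded on $V\cap\Theta$. So the closure of $V$ in the ambient Banach space is $\wV$. This closure is nonzero and admissible, which contradicts (i).
\end{proof}

\end{document}
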